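# RANDOM WALK ON THE TRACE OF A CRITICAL BRANCHING RANDOM WALK IN DIMENSION EIGHT AND ABOVE

Claude

*Autonomous unpublished manuscript*

The trace of a critical branching random walk with $n$ particles is the simplest model of a large critical cluster in $\mathbb Z^d$. Ben Arous, Cabezas and Fribergh have shown that, for $d>14$, simple random walk on this graph converges after rescaling to Brownian motion on the integrated super-Brownian excursion.

We prove this convergence for every $d\ge 8$, including the critical dimension. When $d=8$, loops occur at all scales, and we compute the exponents of the resulting logarithmic corrections. Graph distances have order $n^{1/2}(\log n)^{-1/2+o(1)}$, effective resistances have order $n^{1/2}(\log n)^{-1+o(1)}$, and the time scale of the walk is $n^{3/2}(\log n)^{-1+o(1)}$. The proofs rest on an ancestral decomposition of spatial Galton–Watson trees and on a law of large numbers that holds along all ancestral lines at once.

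## 1. Introduction, motivations and main results.

1.1. *Motivation.* The "ant in the labyrinth" is the simple random walk on a large critical cluster. In high dimension, a cluster with $n$ vertices is expected to resemble a critical Galton–Watson (GW) tree whose vertices are labeled by a random walk. This leads to two predictions.

- At large scales, the graph distance and the effective resistance are both proportional to the genealogical distance.
- The rescaled walk converges to Brownian motion on the integrated super-Brownian excursion (ISE).

The corresponding exponents were obtained by Kesten [15] for trees, and in [4, 16] for percolation. Croydon [7] constructed the limiting diffusion for $d\ge8$, where the limiting tree is embedded without double points. He also proved convergence for a walk that moves on the genealogical tree itself. Self-intersections were taken into account by Ben Arous, Cabezas and Fribergh, who gave general conditions for convergence [5] and verified them for the trace of a branching random walk in dimension $d>14$ [6]. To our knowledge, the dimensions $8\le d\le14$ have remained open.

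Dimension eight is critical, since two distant parts of the tree have about $n^{2-d/4}$ pairs of particles at a common position. For the *oriented* trace, whose critical dimension is six, the resistance is known to be polynomially sublinear below that dimension [14] and to gain at least a power of the logarithm at it [13]. For the trace of a single random walk in $\mathbb Z^4$, the exact logarithmic exponent is due to Shiraishi [22], and the scaling limit to Croydon and Shiraishi [9].

Our proof shares some tools with the work of Marckert and Miermont [21] on bipartite maps. They read the geometry of a random graph on a labeled GW tree. They then use an ancestral decomposition to prove a law of large numbers uniformly along ancestral lines, and conclude with an invariance principle. Here the quantity averaged along ancestral lines is a resistance or a distance, and the new task is to measure its failure to be additive.

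1.2. *Traces of spatial GW trees.* Let $\mu$ be an offspring distribution with mean $1$, variance $\sigma^2>0$ and some exponential moments. Let $T_n$ be a GW tree conditioned to have $n$ vertices, where $n$ runs over the values for which this makes sense.

The edges of all our trees carry independent simple random walk steps in $\mathbb Z^d$. These define positions $X(u)$, with the root at $0$. We write $d_T$ for the distance in the tree.

The *trace* of a subtree $A$ is the graph formed by the lattice edges $\{X(u),X(v)\}$, for $u,v$ adjacent in $A$. Each edge is kept once. Let $G_n$ be the trace of $T_n$.

The letter $\rho$ stands for either the effective resistance $R$ or the graph distance $D$. We write $\rho_A(u,v)$ for its value between $X(u)$ and $X(v)$ in the trace of $A$. Then $\rho_A$ is a pseudometric, $\rho_A\le d_T$, and $\rho_A$ decreases when $A$ grows.

Let $\xi,\hat\xi,\tilde\xi$ have laws $\mu(j)$, $j\mu(j)$ and $j(j-1)\mu(j)/\sigma^2$. A *bush* is a root with a random number of children, each of which starts an independent GW tree. It is *regular* if this number is distributed as $\hat\xi-1$. The *block* $B_k$ is a path $w_0,\dots,w_k$ with independent regular bushes at its interior vertices. We set
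$$\psi_\rho(k)=k^{-1}E[\rho_{B_k}(w_0,w_k)].$$

1.3. *Snakes.* Let $\mathrm e$ be a normalized Brownian excursion, and let $(\mathcal T,d_{\mathrm e},\lambda)$ be the rooted measured real tree that it codes. Given $\mathrm e$, let $\mathrm r$ be a continuous centered Gaussian process in $\mathbb R^d$, with independent coordinates of covariance $\min_{[s,t]}\mathrm e$. It induces a map $\phi:\mathcal T\to\mathbb R^d$.

List the vertices of $T_n$ in depth-first order as $u(0),\dots,u(n-1)$. The invariance principle for spatial GW trees [1, 12] states that, for the uniform topology,
$$\Big(\frac{\sigma}{2\sqrt n}\,|u(\lfloor nt\rfloor)|,\ \frac{\sqrt{\sigma d/2}}{n^{1/4}}\,X(u(\lfloor nt\rfloor))\Big)_{0\le t<1}\xrightarrow{(d)}(\mathrm e,\mathrm r).\tag{1}$$
(For vector labels, tightness is checked coordinatewise, and the marginals follow from the central limit theorem given the tree.) Let $\mathcal B$ be the Brownian motion on $\mathcal T$ associated with the resistance metric $d_{\mathrm e}$ and the measure $\lambda$, started at the root. The process $\phi(\mathcal B)$ is Brownian motion on the ISE.

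1.4. *Main results.*

THEOREM 1. *Let $d\ge8$ and $\rho\in\{R,D\}$. The function $\psi_\rho$ is slowly varying, and it has a positive limit if $d\ge9$. With $k=\lfloor\sqrt n\rfloor$,*
$$\max_{u,v\in T_n}\frac{|\rho_{T_n}(u,v)-\psi_\rho(k)\,d_T(u,v)|}{\psi_\rho(k)\sqrt n}\longrightarrow0\quad\text{in probability.}$$

THEOREM 2. *If $d=8$, then*
$$\psi_R(k)=(\log k)^{-1+o(1)},\qquad \psi_D(k)=(\log k)^{-1/2+o(1)}.$$

THEOREM 3. *Let $d\ge8$ and $k=\lfloor\sqrt n\rfloor$. There is a constant $c_*>0$ such that the following holds.*

(i) *Equip $G_n$ with the metric $\sigma\rho/(2\psi_\rho(k)\sqrt n)$, the degree measure divided by $2c_*n$, the root $0$, and the embedding $z\mapsto\sqrt{\sigma d/2}\,n^{-1/4}z$. It converges in distribution to $(\mathcal T,d_{\mathrm e},\lambda,\phi)$ for the rooted spatial Gromov–Hausdorff–Prokhorov topology.*

(ii) *Let $Y^n$ be the simple random walk on $G_n$ started at $0$, and let $\tau_n=4c_*\sigma^{-1}n^{3/2}\psi_R(k)$. Under the annealed law, for the locally uniform topology,*
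$$\big(\sqrt{\sigma d/2}\;n^{-1/4}\,Y^n_{\lfloor\tau_nt\rfloor}\big)_{t\ge0}\xrightarrow{(d)}\big(\phi(\mathcal B_t)\big)_{t\ge0}.$$

1.5. *Comments and organization of the paper.* The two exponents in Theorem 2 differ because of the shape of the loops. A loop is created when two side branches of a path meet, so it offers a detour of positive length. Such a detour always lowers the resistance, but it lowers the distance only when it is short. We do not remove the $o(1)$ terms, and we do not treat $d\le7$.

The counting identity in Section 3 adapts Lawler's method for random walks in $\mathbb Z^4$ [17]. Intersections of branching random walks in dimension eight were studied in [2], and Baran [3] found the order of a nonintersection probability close to the one in Proposition 6. We need the exact constant, so we give a full proof. The idea of reading the logarithmic exponent from long-range intersections is already present in [22].

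Section 2 collects the tools. Section 3 estimates the probability of loops. Section 4 shows that $\rho$ is asymptotically additive. Theorem 2 is proved in Section 5, and Theorems 1 and 3 in Section 6. From now on $d\ge8$ and $\psi=\psi_\rho$.

## 2. Ancestral decomposition and gluing.

2.1. *Dressed trees.* We use the following forms of the ancestral decomposition; compare [21], Lemma 12.

- The expected sum of a functional over the vertices $u$ of generation $s$ of a GW tree is its expectation for a path of length $s$ from the root to $u$. This path carries a GW tree at $u$ and regular bushes at its other vertices, and it always continues through a uniformly chosen child.
- In a regular bush, the same holds for $s\ge1$ with a factor $\sigma^2$. The root then keeps $\tilde\xi-2$ other children.
- A sum over ordered pairs of vertices of a GW tree, neither an ancestor of the other, leads in the same way to a tripod. The factor is $\sigma^2$, and the branch point has $\tilde\xi-2$ other children.

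Fix a constant $K$. A *dressed tree of order $k$* consists of a deterministic tree, called its *skeleton*, and an independent bush at each skeleton vertex. The skeleton has at most $Kk$ edges and at most three leaves. The bushes are regular, except that at the leaves and at the branch point the number of children may also be $0$, $\xi$ or $\tilde\xi-2$. The *depth* of a vertex is its distance to the root of its bush. A bush reaches depth $h$ with probability at most $C/h$.

Let $p_t$ be the law of simple random walk at time $t$. We use the following standard estimates [18], where $z-z'$ has even parity:
$$\begin{gathered}p_t(z)\le C(1+t)^{-d/2},\qquad |p_t(z)-p_t(z')|\le C|z-z'|\,t^{-(d+1)/2},\\ \|p_t(\cdot-z)-p_t(\cdot-z')\|_1\le C|z-z'|\,t^{-1/2}.\end{gathered}\tag{2}$$
If $d=8$, then $p_t(0)\sim2\kappa t^{-4}$ along even $t$, for a constant $\kappa>0$. Moreover, if $o\le L/2$ and $p_o(z)>0$, averaging the second estimate gives
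$$|p_{L-o}(z)-p_L(0)|\le CL^{-9/2}(|z|+\sqrt o).\tag{3}$$

2.2. *A uniform bound along ancestral lines.* For two vertices $x,y$ of a tree, let $T[x,y]$ consist of the path from $x$ to $y$ and of everything attached to its interior vertices. Put $\rho[x,y]=\rho_{T[x,y]}(x,y)$. This quantity is subadditive along paths. In particular $k\psi(k)$ is subadditive, so that
$$\psi(2k)\le\psi(k),\qquad \psi(k')\le\psi(k)+k/k'\quad\text{for }k\le k'.\tag{4}$$

LEMMA 4. *Let $0<\eta<1/2$, and let $m$ be an integer in $[k^{1-\eta}/2,k^{1-\eta}]$. Consider a dressed tree of order $k$, or $T_n$ with $k=\lfloor\sqrt n\rfloor$. With probability at least $1-C_\eta k^{-9}$,*
$$\rho[x,y]\le\psi(m)\,d_T(x,y)+k^{1-\eta/3}\quad\text{whenever }d_T(x,y)\le k\log k.$$

PROOF. We may assume that no depth exceeds $k^{10}$. Call a path *plain* if it is part of an ancestral line of a bush or of $T_n$, or part of the skeleton with no branch point in its interior. Every path is a union of at most four plain ones.

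Under the ancestral decomposition, a plain path splits into independent copies of $B_m$ and a remainder of length at most $m$. Each copy contributes a variable in $[0,m]$ with mean $m\psi(m)$. By Hoeffding's inequality, their sum exceeds its mean by $k^{1-\eta/3}/8$ with probability at most $\exp(-ck^{\eta/3}/\log k)$.

The expected number of plain paths is polynomial in $k$, so a union bound concludes. For $T_n$, the conditioning costs only a further factor $Cn^{3/2}$. $\square$

2.3. *A gluing lemma.* Let $H_1,\dots,H_q$ be finite connected subgraphs of $\mathbb Z^d$, called *pieces*. Let $H$ be a connected graph obtained from their disjoint union by identifying some vertices that have the same position. Let $Z$ be a set of vertices of $H$ that contains the identified ones. Let $H'$ be the union of the pieces inside $\mathbb Z^d$.

LEMMA 5. *Let $r\ge1$. Suppose that any two distinct vertices of $H$ with the same position are within $\rho_H$-distance $r$ of a common point of $Z$. Then*
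$$|\rho_{H'}(x,y)-\rho_H(x,y)|\le4qr|Z|\qquad\text{for all }x,y.$$

PROOF. Put $h=\rho_H(x,y)$. If $\rho=D$, let $f=D_H(x,\cdot)\wedge h$. If $\rho=R$, let $f$ be the voltage of the unit current, normalized by $f(x)=0$ and $f(y)=h$. In both cases $|f(a)-f(b)|\le\rho_H(a,b)$. For $R$, this follows from reciprocity and the maximum principle [20].

Let
$$I=\bigcup_{z\in Z}[f(z)-r,f(z)+r],\qquad \varphi(t)=\mathrm{Leb}([0,t]\setminus I).$$
Then $\varphi\circ f$ is well defined on $H'$, and $\varphi(h)\ge h-2r|Z|$. For $D$, this function is $1$-Lipschitz and $D_{H'}\le D_H$, which proves the claim.

For $R$, a total current $1$ crosses almost every level of $f$ in $(0,h)$. The energy of $\varphi\circ f$ on $H'$ is therefore at most
$$\sum_{e\in H}|\nabla f(e)|\,|\nabla(\varphi\circ f)(e)|=\varphi(h).$$
Dirichlet's principle gives $R_{H'}(x,y)\ge\varphi(h)$.

Conversely, push the unit current to $H'$. If an edge of $H$ shares its image with another edge, then both its endpoints have voltages in $I$, and these differ by at most $1$. By the same level-crossing identity, such edges carry energy at most $(2r+2)|Z|$. Merging them multiplies this energy by at most $q$. Thomson's principle concludes. $\square$

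## 3. The probability of loops.

3.1. *Locally first pairs.* A pair of vertices $(x,y)$ is *coincident* if $X(x)=X(y)$. Coincident pairs come in clusters, and we count clusters through their first elements.

The *$m$-box* of a vertex $u$ is the set of vertices reached from $u$ by at most $m$ steps toward the root, followed by at most $m$ steps away from it. Note that $x$ is in the $m$-box of $u$ if and only if $u$ is in the $m$-box of $x$.

Pairs are ordered lexicographically, using the depth-first order $\prec$. In a dressed tree, we extend this order by ranking the bushes arbitrarily. A pair $(u,v)$ is *$m$-first* if there is no earlier pair $(x,y)$, with $x$ in the $m$-box of $u$ and $y$ in that of $v$, such that
$$X(x)-X(u)=X(y)-X(v).$$

Take an infinite line of ancestors $u=u_0,u_1,\dots$, dressed as in the ancestral decomposition, and an independent copy $v=v_0,v_1,\dots$. Put $X(u)=X(v)=0$. Let $F_m$ be the event that $(u,v)$ is $m$-first, and let $\Phi(m)=P(F_m)$. The events $F_m$ decrease with $m$.

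PROPOSITION 6. *If $d\ge9$, then $\inf_m\Phi(m)>0$. If $d=8$, then*
$$\Phi(m)\sim\frac{12}{\sigma^4\kappa\log m}.$$

Let $S_i=X(u_i)$. Let $K_0=1$, and for $i\ge1$ let $K_i$ be the number of children of $u_i$ that come after $u_{i-1}$, so that $EK_i=\sigma^2/2$. Let $\mathcal G$ be generated by the tree of $v$, the variables $S_i$ and $K_i$, and the subtrees to the left of the line $(u_i)$. The events $F_m$ belong to $\mathcal G$.

Let $\Gamma_m$ be the conditional expectation, given $\mathcal G$, of the number of coincident pairs $(x,y)$ in the two $m$-boxes with $x\succeq u$. Then
$$\Gamma_m=\sum_\alpha\Gamma^\alpha,\qquad\Gamma^\alpha=K_i\sum_y p_t(X(y)-S_i).$$
Here $\alpha=(i,t,j,s)$ ranges over $\{0,\dots,m\}^4$, with $t\ge1$ if $i\ge1$, and $y$ ranges over the vertices of depth $s$ in the bush of $v_j$.

Put $L=i+t+j+s$. Then $E\Gamma^\alpha\le Cp_L(0)$, and $E\Gamma^\alpha=\frac12\sigma^4p_L(0)$ when $i,j,s\ge1$. In particular, $\sup_mE\Gamma_m<\infty$ if $d\ge9$.

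LEMMA 7. *If $d=8$, then $E\Gamma_m\sim\frac1{12}\sigma^4\kappa\log m$ and $\operatorname{Var}\Gamma_m\le C\log m$.*

PROOF. There are about $L^3/6$ indices with a given sum $L\le m$. Indices with $L>m$, or with a zero coordinate, contribute $O(1)$ to the mean. This gives the first statement.

For the variance, take $\alpha,\alpha'$ with sums $L'\le L$. Represent $p_t$ and $p_{t'}$ by two fresh walks. For given $y,y'$, we must then estimate the probability that two cycles, of lengths $L$ and $L'$, both close.

These cycles share a path, of length $o$ say. They form a theta graph with arms of lengths $o$, $L-o$ and $L'-o$. Let $M=L+L'-2o$. Both cycles close exactly when the three arms have equal displacements. Conditioning on the shortest arm bounds this probability by
$$C(1+L)^{-4}(1+L'\wedge M)^{-4}.\tag{5}$$
If $j\ne j'$, the expected number of pairs $(y,y')$, weighted by $K_iK_{i'}$, is bounded. If $j=j'$, it is bounded for each depth $c$ of the last common ancestor of $y$ and $y'$.

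*Terms with $L'\ge L/2$.* If $j\neq j'$, then $M$ is the sum of the six variables $t,t',|i-i'|,s,s',|j-j'|$, and two free parameters remain. If $j=j'$, it is the sum of the five variables $t,t',|i-i'|,s-c,s'-c$, and three free parameters remain. By (5), the terms with $L\in[a,2a)$ contribute at most
$$Ca^{-4}\Big(a^2\sum_{M\le4a}(1+M)+a^3\sum_{M\le4a}1\Big)=O(1).$$
Summing over dyadic $a\le 4m$ gives $O(\log m)$.

*Terms with $L'<L/2$, and $j=j'$ or $i=i'$.* Given $L$ and $L'$, there are at most $C(1+L')^4L^2$ choices of indices, including $c$. Here $M\ge L'$, so by (5) these terms contribute at most $C\sum_{L\le4m}\sum_{L'<L}L^{-2}=O(\log m)$.

*Remaining terms.* The weights now factorize. Let $V$ be the displacement along the shared path, and let $A$ be the event that the shorter cycle closes. The covariance is at most
$$C\,E\big[\mathbf 1_A\,|p_{L-o}(V)-p_L(0)|\big].$$
On $A$, the norm $|V|$ is also that of the displacement along the rest of the shorter cycle. Conditioning on the shorter of these two parts gives $E[|V|\mathbf 1_A]\le C(1+L')^{-7/2}$. By (3), the covariance is at most $CL^{-9/2}(1+L')^{-7/2}$. The sum of these terms is at most
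$$C\sum_{L\le 4m}L^{-3/2}\sum_{L'<L}(1+L')^{-1/2}=O(\log m).\qquad\square$$

PROOF OF PROPOSITION 6. Take two independent spatial GW trees cut at generation $m$, started at $0$ and at $z$. Let $N_z$ be the number of coincident pairs with one vertex in each. Then $\sum_zEN_z=(m+1)^2$.

Decompose $N_z$ according to the first coincident pair, whose generations we call $i$ and $j$. The ancestral decomposition gives
$$(m+1)^2=\sum_{0\le i,j\le m}E[\mathbf 1_{F_{ij}}\Gamma_{ij}].$$
Here $F_{ij}$ and $\Gamma_{ij}$ are defined like $F_m$ and $\Gamma_m$, with the two boxes replaced by the first $m$ generations of descendants of $u_i$ and of $v_j$.

Let $m'=\lfloor m/\log^2m\rfloor$. These sets of descendants are contained in the $m$-boxes. They contain the $m'$-boxes when $m'\le i,j\le m-m'$. The other indices contribute at most $Cmm'E\Gamma_m=o(m^2)$. Therefore
$$E[\mathbf 1_{F_m}\Gamma_{m'}]\le1+o(1),\qquad E[\mathbf 1_{F_{m'}}\Gamma_m]\ge1-o(1).\tag{6}$$
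If $d\ge9$, then $\sup_m\Gamma_m$ is integrable, and the second inequality shows that $P(\bigcap_mF_m)>0$.

Let $d=8$. The first inequality, Lemma 7 and the Cauchy–Schwarz inequality give
$$c\,\Phi(m)\log m\le2+C\sqrt{\Phi(m)\log m}.$$
Hence $\Phi(m)\le C/\log m$. By (6) and Lemma 7, it remains to prove that
$$E\big[\mathbf 1_{F_a}|\Gamma_b-E\Gamma_b|\big]\to0\qquad\text{for }a,b\in\{m,m'\}.\tag{7}$$

Fix a small $\varepsilon>0$, and let $\ell=\lfloor m^\varepsilon\rfloor$, $\ell_1=\lfloor\ell^{1/2}\rfloor$ and $\ell_0=\lfloor\ell^{1/8}\rfloor$. Write $\Gamma_b=\Gamma_\ell+\Gamma'+\Gamma''$, where $\Gamma''$ collects the terms of $\Gamma_b-\Gamma_\ell$ with $i\wedge j\le\ell_1$. Then $E\Gamma''\le C\ell_1/\ell\to0$. By Cauchy–Schwarz, $\Gamma_\ell$ contributes at most $C\sqrt\varepsilon$ to (7).

The variable $\Gamma'$ depends on the two $\ell_0$-boxes only through $X(u_{\ell_1})-X(v_{\ell_1})$. By (2), it can be coupled with a copy that is independent of these boxes, so that the two differ with probability at most $C\ell^{-1/8}$. Lemma 7 gives $\|\Gamma'\|_2\le C\log m$ and $E|\Gamma'-E\Gamma'|\le C\sqrt{\log m}$. Since $F_a\subset F_{\ell_0}$, the contribution of $\Gamma'$ to (7) is at most
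$$C\Phi(\ell_0)\sqrt{\log m}+C\ell^{-1/16}\log m\longrightarrow0.$$
Letting $\varepsilon\to0$ proves (7). $\square$

3.2. *Long loops.* A pair *straddles* a vertex $w$ if the path joining its two vertices contains $w$. Let $\Lambda(w)$ be the largest tree distance of a coincident pair straddling $w$.

LEMMA 8. *Let $w$ be a skeleton vertex of a dressed tree of order $k$, and let $\ell\ge2$. The probability that some coincident pair straddling $w$ has distance in $[\ell,2\ell)$ is at most*
$$\frac{C}{\log\ell}\Big(1\wedge\frac{k^2}{\ell^2}\Big)+C\ell^{-1/2}.$$

PROOF. A straddling pair is described by four parameters whose sum is its distance $L$: the distances from $w$ to the roots of its two bushes, and its two depths. The expected number of such pairs at distance $L$ is thus at most $C(L^3\wedge k^2L)$. For $d\ge9$, the lemma follows from (2).

For $d=8$, let $m=\lfloor\sqrt\ell\rfloor$. Consider the coincident pairs in question that have a depth at most $m$, or a distance within $4m$ of $\ell$ or $2\ell$. Their expected number is at most $Cm/\ell$.

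If there is no such pair, then the first coincident pair in question is $m$-first. Indeed, all pairs in its two boxes still straddle $w$ and have distance in $[\ell,2\ell)$.

Under the ancestral decomposition, the two boxes have the law of Section 3.1, and $L-2m$ steps of the path are independent of them. A given pair is therefore coincident and $m$-first with probability at most $C\ell^{-4}\Phi(m)$. Proposition 6 concludes. $\square$

Write $\Lambda=\Lambda(w)$. Summing over dyadic $\ell$ gives, for fixed $\delta\in(0,1/2)$ and large $k$,
$$\begin{aligned}P(\Lambda\ge\delta k)&\le\frac{C\log(1/\delta)}{\log k},&P(\Lambda>k/\delta)&\le\frac{C\delta^2}{\log k},\\ E[\Lambda;\Lambda<\delta k]&\le\frac{C\delta k}{\log k},&E[\Lambda\wedge k]&\le\frac{Ck}{\log k}.\end{aligned}\tag{8}$$

3.3. *Cut edges.*

LEMMA 9. *If $d\ge9$, then $\inf\psi>0$. If $d=8$, there is a constant $C_0$ such that $\psi(k)\ge(\log k)^{-C_0}$ for large $k$.*

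PROOF. In the setting of Section 3.1, let $m\ge2$, and let $A$ be the set of positions of the $m$-box of $v$. Let $Q$ be the event that $u_1,\dots,u_m$ and their bushes, cut at depth $m$, all avoid $A$.

Condition on $A$ and $S_1,\dots,S_m$. If some $S_i$ belongs to $A$, then both $Q$ and $F_m$ fail. Otherwise, let $a_i$ be the probability that the subtree of one side child of $u_i$ avoids $A$. Some neighbor of $S_i$ lies outside $A$, so $a_i\ge\mu(0)/2d$.

By Jensen's inequality, the conditional probability of $Q$ is at least
$$\prod_i a_i^{\sigma^2}\ge\exp\Big(-C\sum_i(1-a_i)\Big).$$
Each $u_i$ has a child to the left of $u_{i-1}$ with a fixed positive probability. So the conditional probability of $F_m$ is at most $\exp(-c\sum_i(1-a_i))$. A second application of Jensen's inequality gives $P(Q)\ge\Phi(m)^p$ for a constant $p\ge1$.

Take $m=k^2$, and an interior vertex $w_i$ of $B_k$. Remove the bush of $w_i$ except for its root, and delete the edge $w_{i-1}w_i$. With probability at least $\Phi(k^2)^p-C/k$, the two resulting trees have disjoint sets of positions. Independently, and with a fixed positive probability, all the children in the bush of $w_i$ are leaves located at $X(w_{i+1})$.

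When both events occur, $\{X(w_{i-1}),X(w_i)\}$ is a cut edge of the trace, and it separates $X(w_0)$ from $X(w_k)$. Different indices $i$ give different cut edges, and $\rho$ is at least their number. Thus $\psi(k)\ge c(\Phi(k^2)^p-C/k)$, and Proposition 6 concludes. $\square$

## 4. Asymptotic additivity.

4.1. *Slow variation.* Index the skeleton of $B_{2k}$ by $w_{-k},\dots,w_k$. Put $w=w_0$, $\Lambda=\Lambda(w)$, $B^-=T[w_{-k},w]$ and $B^+=T[w,w_k]$. Define the *defect*
$$\Delta_k=\rho[w_{-k},w]+\rho[w,w_k]-\rho[w_{-k},w_k].$$
Then $0\le\Delta_k\le2k$ and $E\Delta_k=2k(\psi(k)-\psi(2k))$. On the event of Lemma 4,
$$\Delta_k\le C\big(\psi(m)(\Lambda\wedge k)+k^{1-\eta/3}\big),\tag{21}$$
with $C$ independent of $\eta$. We give this bound the number (9) in what follows.

To prove (9) when $\Lambda>k$, bound $\Delta_k$ by $\rho[w_{-k},w]+\rho[w,w_k]$. When $\Lambda\le k$, apply Lemma 5 to the traces of $B^-$, $B^+$ and the bush of $w$, glued at $Z=\{w\}$. Coincident vertices in different pieces are within tree distance $\Lambda$ of $w$. The path from such a vertex to $w$ splits into two paths $[a,b]$ for which $T[a,b]$ stays in its piece. We may thus take $r=\psi(m)\Lambda+2k^{1-\eta/3}$.

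LEMMA 10. *If $d\ge9$, then $\psi$ has a positive limit. For all $d\ge8$,*
$$\lim_{\eta\to0}\limsup_{k\to\infty}\ \max_{k^{1-\eta}\le\ell\le k^{1+\eta}}\Big|\frac{\psi(\ell)}{\psi(k)}-1\Big|=0.$$

PROOF. For $d\ge9$, use subadditivity and Lemma 9.

Let $d=8$ and $y_j=\psi(2^j)$, which is nonincreasing. By (8), (9) and Lemma 9, for each $\eta$ and all large $j$,
$$y_j-y_{j+1}\le\frac{C_1}{j}\,y_{\lfloor(1-\eta)j\rfloor},\tag{10}$$
with $C_1$ independent of $\eta$. Put $j_i=\lceil(1+2\eta)^i\rceil$ and $z_i=y_{j_i}$. Summing (10) gives $z_i-z_{i+1}\le C_2\eta z_{i-1}$ for large $i$.

Choose $\eta$ so that $C_2\eta\le1/4$ and $(1+2\eta)^{C_0}<2$. Then $z_{i-1}\le2z_i$ implies $z_i\le2z_{i+1}$. By Lemma 9, the inequality $z_{i-1}\le2z_i$ holds for arbitrarily large $i$, and hence for all large $i$.

Returning to (10), we obtain $y_j-y_{j+1}\le Cy_j/j$. This proves the lemma along powers of $2$. The general case follows by comparing $\ell$ with powers of $2$ close to $k^{1\pm2\eta}$, using (4) and Lemma 9. $\square$

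Lemmas 4 and 10 provide a constant $c>0$ such that the event
$$\mathcal U=\{\rho[x,y]\le2\psi(k)d_T(x,y)+k^{1-c}\text{ whenever }d_T(x,y)\le k\log k\}$$
has probability at least $1-Ck^{-9}$. On $\mathcal U$, the bound (9) holds with $\psi(m)$ replaced by $\psi(k)$, and $\eta/3$ by $c$.

The same lemmas show that, uniformly in $\ell\le Kk$,
$$E\big|\rho_{B_\ell}(w_0,w_\ell)-\psi(k)\ell\big|=o(\psi(k)k).\tag{11}$$
Indeed, Lemma 4 with small $\eta$ bounds the positive part of this difference, while its mean is $(\psi(\ell)-\psi(k))\ell=o(\psi(k)k)$.

4.2. *Distances between two points.*

PROPOSITION 11. *Fix $\varepsilon>0$. Uniformly over dressed trees $T$ of order $k$ and over skeleton vertices $x,y$,*
$$P\big(|\rho_T(x,y)-\psi(k)d_T(x,y)|>\varepsilon\psi(k)k\big)\longrightarrow0.$$
*The same holds for two independent uniform vertices of $T_n$, with $k=\lfloor\sqrt n\rfloor$.*

PROOF. Let $Z$ consist of $x$, $y$, and the branch point of the skeleton if it lies between them. Cut the tree into at most five pieces: the blocks $T[z,z']$ between consecutive points of $Z$, and, for each $z\in Z$, everything else attached at $z$. Glue their traces at $Z$ to form $H$. Then $\rho_H(x,y)=\sum\rho[z,z']$.

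Fix $\delta>0$. By Lemma 4, (8) and (11), the following hold with probability tending to $1$:

(a) the event $\mathcal U$ occurs;

(b) $\Lambda(z)<\delta k$ for each $z\in Z$;

(c) $|\rho[z,z']-\psi(k)d_T(z,z')|\le\delta\psi(k)k$ for each block.

A coincident pair in different pieces straddles a point of $Z$. By (a) and (b), Lemma 5 applies with $r=C\delta\psi(k)k$. Together with (c), this proves the first statement.

In $T_n$, the root and the two uniform vertices span a tripod. By (1), its three legs have lengths in $[\delta'k,Kk]$ with probability close to $1$, if $\delta'$ is small and $K$ is large. Fix such lengths. On this event, the law of the marked tree is at most $Cn^{-2}n^{3/2}$ times the law of a dressed tree, restricted to total size $n$.

The size of a regular bush has tail $\sim cs^{-1/2}$. By Gnedenko's local limit theorem [11], the total size of the interior bushes of one leg takes any given value with probability at most $C(\delta'k)^{-2}$.

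Now consider an event that does not depend on the interior bushes of some leg. Summing over the $(Kk)^3$ possible lengths, its probability in $T_n$ is at most $C_{\delta',K}$ times its largest probability in a dressed tree.

The failure of (c) does not involve the leg of the root. The failure of (b) is a union of three events of this kind, because a pair of vertices misses the interior bushes of at least one leg. Finally, (a) holds in $T_n$ by Lemma 4. The argument above therefore applies. $\square$

## 5. The logarithmic corrections in dimension eight.

Let $d=8$, $\theta_R=1$ and $\theta_D=1/2$. Theorem 2 follows from the next result.

PROPOSITION 12. *As $k\to\infty$,*
$$E\Delta_k\sim2\theta_\rho\log2\;\frac{\psi(k)k}{\log k}.$$

Indeed, this gives $y_{j+1}/y_j=1-(\theta_\rho+o(1))/j$. Hence $y_j=j^{-\theta_\rho+o(1)}$, and Lemma 10 extends the estimate to all $k$.

5.1. *Reduction to a single loop.* We keep the notation of Section 4.1 and write $\psi=\psi(k)$. Fix small $\delta,\eta>0$, and let $m=\lfloor k^{1-\eta}\rfloor$. We let $k\to\infty$ first, then $\eta\to0$, and finally $\delta\to0$.

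Call a pair *long* if it is coincident, straddles $w$, and has distance at least $\delta k$. We list a long pair with its first vertex in $B^-$ or in the bush of $w$, and its second vertex in $B^+$ or in the bush of $w$.

Suppose that $u$ has depth $s$ in the bush of $w_{-i}$, and that $v$ has depth $t$ in the bush of $w_j$, where $1\le i,j<k$. Put $L=i+j+s+t$. Let $\Pi$ be the set of such pairs $(u,v)$ that are coincident and $m$-first, and satisfy
$$\delta k\le L\le k/\delta,\qquad s\wedge t\ge\delta^2k.\tag{12}$$
A pair $(u,v)\in\Pi$ is *good* if the following two conditions hold.

(G1) Every long pair lies in the product of the $m$-boxes of $u$ and $v$.

(G2) Between any two of $w_{-k},w,u$, the metric $\rho_{B^-}$ is within $\delta^3\psi k$ of $\psi d_T$. The same holds for $w_k,w,v$ in $B^+$.

There is at most one good pair, because two distinct $m$-first coincident pairs cannot lie in each other's boxes.

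LEMMA 13. *For large $k$, we have $P(\Lambda\ge\delta k,\ \Pi=\varnothing)\le C\delta/\log k$. The expected number of pairs in $\Pi$ that are not good is at most $C_\delta\eta/\log k$.*

PROOF. For the first claim, we may assume by (8) that $\Lambda\le k/\delta$. Consider the long pairs that have a depth at most $m$, a vertex in the bush of $w$, or a distance at most $\delta k+4m$. Their expected number is $O_\delta(m/k)$.

If there is none, the first long pair is $m$-first. It then belongs to $\Pi$ unless $s\wedge t<\delta^2k$. As in Lemma 8, the expected number of such exceptions is at most
$$C\Phi(m)\,\delta^2k\sum_{L\ge\delta k}L^{-2}\le C\delta/\log k.$$

For the second claim, there are $O_\delta(k^4)$ choices of $(i,j,s,t)$. We fix one and apply the ancestral decomposition to $u$ and $v$.

*Failure of* (G1). Enlarge the skeleton by adding the ancestral lines of $u$ and $v$. Let $\mathcal C$ be the class of straddling pairs $(x,y)$, listed as above, that have distance at least $\delta k$ and lie outside the product of the two boxes.

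Describe such a pair by the points $p,q$ at which $x,y$ are attached to the enlarged skeleton, and by the depths $b,c$ of $x,y$ above these points. Put
$$r=d_T(x,y)\wedge\big(d_T(x,u)+d_T(v,y)\big).$$
Then $r>m$. The number of choices of $(p,q,b,c)$ with a given $r$ is at most $C(r^3\wedge(k/\delta)^2r)$. For each choice, the expected number of pairs is bounded.

Identify $u$ with $v$, so that the enlarged skeleton contains one cycle, of length $L$. A shortest path from $p$ to $q$ uses at most half of this cycle. Together with the branches to $x$ and $y$, it forms a second cycle, of length $r$. If both pairs are coincident, both cycles close. Reveal the steps of the second cycle first, and then the remaining steps of the first. By (2), both close with probability at most
$$C_\delta k^{-4}r^{-4}.\tag{13}$$
With $m'=\lfloor\sqrt m\rfloor$, this bound remains valid conditionally on any $4m'$ of the steps.

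Call $(x,y)$ *marginal* in the following cases:

- one of $b$, $c$, $|b-m|$, $|c-m|$, $d_T(p,u)$, $d_T(q,v)$ is at most $m'$;
- $d_T(x,y)\le\delta k+2m'$.

In each case, one of the four parameters is confined to $O(m')$ values once the other three are given. The sum of $r^{-4}$ over marginal choices is therefore at most $Cm'/m$.

If no coincident pair of $\mathcal C$ is marginal, then the first coincident pair $(x,y)$ of $\mathcal C$ is $m'$-first, since the product of its $m'$-boxes lies in $\mathcal C$. The pair $(u,v)$ is also $m'$-first. The four $m'$-boxes are then disjoint and independent, with the law of Section 3.1.

By (13), the expected number of pairs in $\Pi$ that violate (G1) is at most
$$C_\delta\Big(\frac{m'}m+\Phi(m')^2\sum_{r>m}\frac{r^3\wedge(k/\delta)^2r}{r^4}\Big).$$
The sum is at most $C\eta\log k+C_\delta$. By Proposition 6, the whole expression is at most $C_\delta\eta/\log k$ for large $k$.

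*Failure of* (G2). By symmetry it suffices to treat $B^-$. Let $A$ consist of the $m$th ancestor of $u$ and its descendants, and let $\tilde u$ be the parent of this ancestor. Then $\tilde B=B^-\setminus A$ is a dressed tree of order $k$, with $K$ depending on $\delta$.

Let $E_1$ be the event that $\rho_{\tilde B}$ differs from $\psi d_T$ by more than $\delta^3\psi k/2$ for two of the vertices $w_{-k},w,\tilde u$. By Proposition 11, $P(E_1)\to0$ uniformly. Moreover, $E_1$ is independent of the event that $(u,v)$ is $m$-first.

Let $\ell=\sqrt{km}$, and let $E_2$ be the event that some coincident pair in $A\times\tilde B$ has distance at least $\ell$. Then
$$P(E_2)\le C\sum_{r\ge\ell}mr^2r^{-4}\le Cm/\ell.$$
Outside $E_1\cup E_2$, apply Lemma 5 to the traces of $\tilde B$ and $A\cup\{\tilde u\}$, with $Z=\{\tilde u\}$ and $r=\ell$. Since $\ell=o(\psi k)$, the part of (G2) that concerns $B^-$ holds.

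Given $B^-$ and the box of $v$, the pair $(u,v)$ is coincident with probability at most $C_\delta k^{-4}$, because $t\ge\delta^2k$. The total contribution is thus at most
$$C_\delta\big(\Phi(m)\,o(1)+m/\ell\big)=o(1/\log k).\qquad\square$$

5.2. *Computation of the constants.* For $\beta,\gamma\ge0$, set
$$W_R(\beta,\gamma)=\frac{\beta^2}{\beta+\gamma},\qquad W_D(\beta,\gamma)=(\beta-\gamma)^+.$$
This is the amount gained when a path of length $\gamma$ is placed in parallel with a path of length $\beta$. Both functions are Lipschitz and homogeneous of degree one.

PROOF OF PROPOSITION 12. Suppose that $\mathcal U$ holds and that $(u,v)$ is good. Form $H$ by gluing the traces of $B^-$, $B^+$ and the bush of $w$ at $w$, and by gluing $u$ to $v$. By (G1), Lemma 5 applies with $Z=\{w,u\}$ and $r=C\delta\psi k$.

For either metric, a graph with three terminals is equivalent to a three-armed star whose arms are determined by the three pairwise values of $\rho$. For $R$, this is network reduction followed by the star–triangle transformation.

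By (G2), the arms for $B^-$ are $\psi(k-i)$, $\psi i$ and $\psi s$, up to $O(\delta^3\psi k)$, and similarly for $B^+$. In $H$, the two arms leading to $w$ are in parallel with the two arms leading to $u$ and $v$. Hence
$$\Delta_k=\psi W_\rho(i+j,s+t)+O(\delta\psi k).\tag{14}$$

By (8), the error in (14) has expectation $O(\delta\log(1/\delta)\psi k/\log k)$. By (8) and (9), the event $\{\Lambda<\delta k\}$ contributes $O(\delta\psi k/\log k)$ to $E\Delta_k$. On the remaining part of $\mathcal U$, we use $\Delta_k\le C\psi k$ and Lemma 13. The complement of $\mathcal U$ is negligible. Since $W_\rho(i+j,s+t)\le2k$, we obtain
$$E\Delta_k=\psi\,E\sum_{(u,v)\in\Pi}W_\rho(i+j,s+t)+O\big(\delta\log(1/\delta)+C_\delta\eta\big)\frac{\psi k}{\log k}.\tag{15}$$

Let $V$ be the displacement along the $2m$ steps of the path from $u$ to $v$ that lie inside the two boxes. By the ancestral decomposition and (3), the expected number of pairs of $\Pi$ with given parameters is
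$$\sigma^4E[\mathbf 1_{F_m}p_{L-2m}(V)]=\sigma^4\Phi(m)\,p_L(0)+O_\delta\big(k^{-4}\sqrt{m/k}\big).$$
The expected sum in (15) is therefore a Riemann sum. It is equivalent to $\sigma^4\kappa\Phi(m)k$ times the integral of
$$W_\rho(i+j,s+t)\,(i+j+s+t)^{-4}$$
over the rescaled region (12). As $\delta\to0$, this region increases to $[0,1]^2\times(0,\infty)^2$.

Direct integration gives
$$\int_0^\infty\frac{\gamma\,W_R(\beta,\gamma)}{(\beta+\gamma)^4}\,d\gamma=\frac1{12\beta},\qquad\int_0^\infty\frac{\gamma\,W_D(\beta,\gamma)}{(\beta+\gamma)^4}\,d\gamma=\frac1{24\beta},$$
and $\int_{[0,1]^2}(i+j)^{-1}\,di\,dj=2\log2$. The full integral is thus $(2\theta_\rho\log2)/12$.

By Proposition 6, $\sigma^4\kappa\Phi(m)\sim12/((1-\eta)\log k)$. Letting $\eta\to0$ and then $\delta\to0$ in (15) ends the proof. $\square$

## 6. Convergence of the trace and of the walk.

6.1. *Proof of Theorem* 1. The statements on $\psi$ are contained in Lemma 10.

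Fix $\varepsilon>0$ and sample $N$ independent uniform vertices of $T_n$. By (1), if $N$ is large, they form an $\varepsilon k$-net for $d_T$ with probability close to $1$, uniformly in large $n$. By Proposition 11, with probability tending to $1$, the metrics $\rho_{T_n}$ and $\psi(k)d_T$ differ by at most $\varepsilon\psi(k)k$ on this net.

On $\mathcal U$, every vertex is within $\rho_{T_n}$-distance $3\varepsilon\psi(k)k$ of a nearest point of the net. The triangle inequality concludes. $\square$

6.2. *Repartition of the edges.* For $i\ge1$, let $\chi_i=1$ if the edge from $u(i)$ to its parent has a different image from all the earlier edges, and let $\chi_i=0$ otherwise. The next lemma is an edge version of the law of large numbers for the range in [19].

LEMMA 14. *There is a constant $c_*>0$ such that $n^{-1}\sum_{i\le nt}\chi_i\to c_*t$ in probability, uniformly in $t\in[0,1]$.*

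PROOF. Define $\chi_i^h$ like $\chi_i$, comparing only with the parent edges of earlier vertices within distance $h$ of $u(i)$. Devroye and Janson [10] proved that the expected number of pairs at distance $L$ in $T_n$ is at most $CnL$. By (2),
$$E\sum_i(\chi_i^h-\chi_i)\le Cn\sum_{L>h}L^{1-d/2}\le Cn/h^2.\tag{16}$$

Let $\gamma_i$ be the indicator that the $h$th ancestor of $u(i)$ exists and has at most $M$ descendants. Encode the spatial tree by its offspring numbers and its steps, in depth-first order. This is an i.i.d. sequence conditioned on an event of probability at least $cn^{-3/2}$.

Away from the two ends, $\gamma_i$ and $\gamma_i\chi_i^h$ are fixed functions of the terms within distance $M$ of $i$. Bounded sequences with finite range of dependence satisfy exponential deviation bounds. Their laws of large numbers therefore hold uniformly in $t$, and survive the conditioning.

For the unconditioned two-sided sequence, $E\gamma_0\to1$ as $M\to\infty$, because a centered random walk oscillates. Thus $\chi^h$ satisfies the lemma with some constant $c_h$. The $c_h$ decrease to a limit $c_*$, and (16) gives the convergence.

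Finally, the expected number of pairs of tree edges with the same image is at most $Cn$, as in (16). By Cauchy–Schwarz, $\sum_i\chi_i$ is at least $(n-1)^2$ divided by the number of such ordered pairs. Hence $c_*>0$. $\square$

6.3. *Proof of Theorem* 3. (i) By Skorokhod's representation theorem, we may assume that the convergences in (1), Theorem 1 and Lemma 14 hold almost surely. For $t\in[0,1)$, match $X(u(\lfloor nt\rfloor))$ with the point of $\mathcal T$ coded by $t$.

The distance $d_T(u(i),u(j))$ is within $2$ of
$$|u(i)|+|u(j)|-2\min_{i\le l\le j}|u(l)|.$$
By (1) and Theorem 1, the distortion of this correspondence tends to $0$. By (1), the rescaled positions of matched points converge uniformly.

Up to moving mass along one edge, the degree measure of $G_n$ is $2\sum_i\chi_i\delta_{X(u(i))}$. By Lemma 14, after division by $2c_*n$, it is the image of a measure on $[0,1]$ that converges to Lebesgue measure. This proves (i).

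(ii) We use Croydon's theorem ([8], Theorem 7.2) in the compact case. It applies to random compact resistance metric spaces equipped with a root, a measure of full support and a continuous map into $\mathbb R^d$. If these converge in distribution for the spatial Gromov–Hausdorff–Prokhorov topology, then the annealed laws of the images of the associated Markov processes converge for the Skorokhod topology.

Apply this to (i) with $\rho=R$. The process associated with the resistance and the degree measure of $G_n$ is the simple random walk with unit-rate holding times. Rescaling the metric and the measure speeds it up by the factor
$$2c_*n\cdot2\sigma^{-1}\psi_R(k)\sqrt n=\tau_n.$$
The limit $\phi(\mathcal B)$ is continuous. The law of large numbers for the holding times therefore transfers the convergence to the discrete-time walk, for the locally uniform topology. $\square$

## REFERENCES

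[1] ALDOUS, D. (1993). The continuum random tree. III. *Ann. Probab.* **21** 248–289.

[2] ASSELAH, A., OKADA, I., SCHAPIRA, B. and SOUSI, P. (2023). Branching random walks and Minkowski sum of random walks. Preprint.

[3] BARAN, Z. Intersections of branching random walks on $\mathbb Z^8$. Preprint.

[4] BARLOW, M. T., JÁRAI, A. A., KUMAGAI, T. and SLADE, G. (2008). Random walk on the incipient infinite cluster for oriented percolation in high dimensions. *Comm. Math. Phys.* **278** 385–431.

[5] BEN AROUS, G., CABEZAS, M. and FRIBERGH, A. (2019). Scaling limit for the ant in high-dimensional labyrinths. *Comm. Pure Appl. Math.* **72** 669–763.

[6] BEN AROUS, G., CABEZAS, M. and FRIBERGH, A. (2019). Scaling limit for the ant in a simple high-dimensional labyrinth. *Probab. Theory Related Fields* **174** 553–646.

[7] CROYDON, D. A. (2009). Hausdorff measure of arcs and Brownian motion on Brownian spatial trees. *Ann. Probab.* **37** 946–978.

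[8] CROYDON, D. A. (2018). Scaling limits of stochastic processes associated with resistance forms. *Ann. Inst. H. Poincaré Probab. Statist.* **54** 1939–1968.

[9] CROYDON, D. A. and SHIRAISHI, D. (2023). Scaling limit for random walk on the range of random walk in four dimensions. *Ann. Inst. H. Poincaré Probab. Statist.* **59**.

[10] DEVROYE, L. and JANSON, S. (2011). Distances between pairs of vertices and vertical profile in conditioned Galton–Watson trees. *Random Structures Algorithms* **38** 381–395.

[11] GNEDENKO, B. V. and KOLMOGOROV, A. N. (1954). *Limit Distributions for Sums of Independent Random Variables.* Addison-Wesley, Cambridge, MA.

[12] JANSON, S. and MARCKERT, J.-F. (2005). Convergence of discrete snakes. *J. Theoret. Probab.* **18** 615–645.

[13] JÁRAI, A. A. and MATA LÓPEZ, D. (2022). Logarithmic correction to resistance. *Ann. Inst. H. Poincaré Probab. Statist.* **58**.

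[14] JÁRAI, A. A. and NACHMIAS, A. (2014). Electrical resistance of the low dimensional critical branching random walk. *Comm. Math. Phys.* **331** 67–109.

[15] KESTEN, H. (1986). Subdiffusive behavior of random walk on a random cluster. *Ann. Inst. H. Poincaré Probab. Statist.* **22** 425–487.

[16] KOZMA, G. and NACHMIAS, A. (2009). The Alexander–Orbach conjecture holds in high dimensions. *Invent. Math.* **178** 635–654.

[17] LAWLER, G. F. (1991). *Intersections of Random Walks.* Birkhäuser, Boston.

[18] LAWLER, G. F. and LIMIC, V. (2010). *Random Walk: A Modern Introduction.* Cambridge Univ. Press.

[19] LE GALL, J.-F. and LIN, S. (2016). The range of tree-indexed random walk. *J. Inst. Math. Jussieu* **15** 271–317.

[20] LYONS, R. and PERES, Y. (2016). *Probability on Trees and Networks.* Cambridge Univ. Press.

[21] MARCKERT, J.-F. and MIERMONT, G. (2007). Invariance principles for random bipartite planar maps. *Ann. Probab.* **35** 1642–1705.

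[22] SHIRAISHI, D. (2012). Exact value of the resistance exponent for four dimensional random walk trace. *Probab. Theory Related Fields* **153** 191–232.
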